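# Gravitational waves determine a spacetime: the inverse problem for the Einstein equations without background matter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small gravitational perturbations, created and measured in an arbitrarily thin neighbourhood of a world line, determine a globally hyperbolic vacuum spacetime up to isometry in the whole causal diamond of that world line. This holds in every dimension $d\ge4$, for every cosmological constant, and with no assumption on topology or conjugate points. The same proof determines the metric for the Einstein–scalar field equations, without the non-degeneracy and linearization stability hypotheses of earlier work.

## 1. Introduction

### 1.1 Previous results

Can an observer determine the surrounding spacetime by creating gravitational waves and recording what comes back? The best results known to me are the following, all in dimension four.

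* Kurylev, Lassas, Oksanen and Uhlmann [KLOU] determine the conformal class for the Einstein–scalar field equations. They assume that four background scalar fields have linearly independent differentials throughout the measurement region (their condition (ND)). This excludes a vacuum background.
* Uhlmann and Wang [UW] determine the metric for a general class of matter models, with applications to scalar and electromagnetic fields. Their general theorem is conditional on a *microlocal linearization stability* hypothesis. It replaces an analysis of the coupled system $\operatorname{Ein}(g)=T$, $\operatorname{div}_gT=0$, which they leave open. They also exclude conjugate points, and remark that this can be avoided.
* Lassas, Uhlmann and Wang [LUW] determine simply connected vacuum spacetimes by adding a Maxwell field and probing with electromagnetic waves.

Here we solve the problem for gravity alone. Scalar fields are allowed, but nothing is assumed about them and they may be absent.

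### 1.2 The theorem

Fix $d=1+n\ge4$, an integer $m\ge0$, and $\mathcal V\in C^\infty(\mathbb R^m)$. Let $u=(g,\phi)$ consist of a metric of signature $(-+\dots+)$ and an $\mathbb R^m$-valued function. The field equations are $E(u)=0$, where
$$
E(u)=\Big(-2\operatorname{Ric}(g)+2\sum_l d\phi_l\otimes d\phi_l+\tfrac4{d-2}\mathcal V(\phi)g,\ \ \Box_g\phi-\mathcal V'(\phi)\Big)
$$
and $\Box_g=\nabla^a\nabla_a$. For $m=0$ these are the vacuum equations with cosmological constant $\mathcal V$.

Let $\mathbb B\subset\mathbb R^n$ be the open unit ball. The *laboratory* is $U=\mathbb R\times\mathbb B$, with coordinates $(t,\mathbf x)$. An *observed spacetime* is a smooth globally hyperbolic solution $(M,u)$, together with a proper embedding $\overline U\hookrightarrow M$ such that $\partial_t$ is future timelike and
$$M=I^+(U)\cap I^-(U).$$

The last condition discards what is out of reach. Indeed, let $\mu:\mathbb R\to M_0$ be a timelike curve in any globally hyperbolic solution, for instance an open segment. Its diamond $M=I^+(\mu)\cap I^-(\mu)$ is globally hyperbolic, and $\mu$ is properly embedded in it. Every neighbourhood of $\mu$ contains a laboratory: take a tube whose radius, and the derivative of whose radius, are small enough.

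A statement about a sequence holds *eventually on $A$* if, on each compact subset of $A$, it holds for all large indices.

**Definition.** An *experiment* is a sequence $u_\nu\to u$ in $C^\infty(M)$ such that

1. $u_\nu=u$ eventually on $J^-(\Sigma)$, for some smooth spacelike Cauchy hypersurface $\Sigma$;
2. $E(u_\nu)=0$ eventually on $M\setminus U$.

Two observed spacetimes *have the same data* if every experiment in either one agrees, eventually on $\overline U$, with some experiment in the other.

Thus the observer applies arbitrarily weak sources in the laboratory and records the fields there. No coordinate condition is imposed. This is a small-perturbation version of the data set used for the Yang–Mills equations in [CLOP2]; the papers in §1.1 record the fields in Fermi coordinates instead.

**Theorem.** *If two observed spacetimes $(M,g,\phi)$ and $(M',g',\phi')$ have the same data, then there is an isometry $(M,g)\to(M',g')$ equal to the identity on $\overline U$.*

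For $m=0$ the converse is immediate, so the data are a complete invariant of an observed vacuum spacetime. For $m>0$ we do not claim to recover $\phi$. As in the earlier work, no energy condition is imposed on the sources.

### 1.3 Method

We use the mechanism by which Oksanen and Zhang [OZ] recover a connection on a known curved spacetime. Every point $y$ is the corner of a broken null geodesic from $U$ to $U$ whose two legs end strictly before their cut points. Perturbing the incoming leg gives three waves, and their interaction is seen on the outgoing leg only through $y$.

Three-wave interactions were introduced to inverse problems in [CLOP1] and used to recover geometry in [FLO]. Our use of Gaussian beams follows [FO]. Reconstruction from earliest arrival times is due to [KLU], and adapting a source to the conservation law is an idea of [KLOU].

Four further ingredients make this work for gravity:

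* conserved sources that need no background matter (§3);
* a comparison of two spacetimes with no common gauge (§4);
* an exact, nowhere vanishing formula for the interaction coefficient (§5);
* a first-intersection argument that deals with cut points in the second spacetime (§7).

Throughout, $(M,u)$ and $(M',u')$ have the same data, and primes refer to $M'$. The constant experiment shows that $u=u'$ on $\overline U$.

## 2. Preliminaries

### 2.1 The equations

Write $\bar k=k-\frac12(\operatorname{tr}_gk)g$ for the trace reversal, which is invertible, and $\xi\odot w=\xi\otimes w+w\otimes\xi$. For pairs $f=(f^1,f^2)$ and $v=(h,\psi)$, put
$$
\langle f,v\rangle=\overline{f^1}{}^{\,ab}h_{ab}+4f^2\cdot\psi,\qquad
B_uf=\operatorname{div}_g\overline{f^1}-2f^2\cdot d\phi .
$$
The pairing is symmetric, and we extend it complex bilinearly. For every $u$, every vector field $X$ and every compactly supported $f$,
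$$
B_uE(u)=0,\qquad B_u\mathcal L_Xu=\Box X^\flat+\operatorname{Ric}(X,\cdot)-2(X\phi)\cdot d\phi, \tag{2.1}
$$
$$
\int\langle f,\mathcal L_Xu\rangle=-2\int (B_uf)(X). \tag{2.2}
$$
The first identity in (2.1) is the contracted Bianchi identity.

The first variation of $\int(R-|d\phi|^2-2\mathcal V)$ is $\frac12\int\langle E(u),v\rangle$. Hence the linearization $L=DE(u)$ at a solution is formally self-adjoint for this pairing.

For $\tilde u=(\tilde g,\tilde\phi)=u+v$, define the usual wave gauge vector and reduced operator by
$$W^c=\tilde g^{ab}(\tilde\Gamma^c_{ab}-\Gamma^c_{ab}),\qquad N(\tilde u)=E(\tilde u)+\mathcal L_W\tilde u .$$
Then
$$
N(\tilde u)=\tilde g^{ab}\nabla_a\nabla_bv+\Big(Q_{\tilde g}(\nabla h,\nabla h)+2\sum_l d\tilde\phi_l\otimes d\tilde\phi_l,\ 0\Big)+r(x,v), \tag{2.3}
$$
where $Q$ is a universal quadratic expression and $r$ contains no derivatives of $v$. Its linearization is
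$$
Pv=\Box v+\Big(2\sum_l d\phi_l\odot d\psi_l,\,0\Big)+(\text{order }0).
$$
With $w(v)=\operatorname{div}\bar h$, we have
$$
Pv=Lv+\mathcal L_{w(v)^\sharp}u,\qquad B_uPv=P_1w(v),\qquad P_1=\Box+(\text{order }0). \tag{2.4}
$$

### 2.2 Hyperbolic theory

We use systems of the form
$$
G^{ab}(x,v)\nabla_a\nabla_bv=A(x,v,\nabla v,\rho),\qquad Y_k\rho_k=A_k(x,v,\nabla v,\rho),
$$
where the $Y_k$ are future timelike vector fields and $\rho$ may be absent. They are symmetric hyperbolic in $(v,\nabla v,\rho)$. Consider a sequence of such systems whose coefficients converge in $C^\infty$ near the zero section, with limit $G(x,0)=g^{-1}$. We need two standard facts.

**(H1) Cauchy stability.** Suppose that $0$ solves the limit system, and solves the $\nu$-th system eventually on $J^-(\Sigma)$. Then there are $(v_\nu,\rho_\nu)\to0$ in $C^\infty(M)$ which solve the systems eventually on $M$ and vanish eventually on $J^-(\Sigma)$.

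**(H2) Energy inequality.** Suppose that the systems are given by linear operators $\mathsf P_\nu$, and that $z_\nu$ vanishes eventually on $J^-(\Sigma)$. For each compact $C$ and each $k$ there are a compact $C'$ and constants $k',c$ such that, for large $\nu$,
$$\|z_\nu\|_{C^k(C)}\le c\,\|\mathsf P_\nu z_\nu\|_{C^{k'}(C')}.$$

These are the usual results of the energy method [Ka, Ri], localized by finite propagation speed to a neighbourhood of the compact set $J^-(C)\cap J^+(\Sigma)$. For (H1) one then exhausts $M$ by compact sets and cuts off. A fixed linear system has retarded and advanced solution operators, which obey the corresponding estimate.

Fix a sequence $\epsilon=\epsilon^\nu\to0$ in $\mathbb R^3\setminus0$ whose directions are dense in the unit sphere. A sequence has an *expansion of order $p$* if it equals a polynomial in $\epsilon$ of degree at most $p$, with smooth coefficients, up to $O(|\epsilon|^{p+1})$ in every $C^\infty$ seminorm. The coefficients are unique, by density of the directions.

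**Lemma 2.1.** *In the setting of (H1), suppose that the system depends smoothly on $\epsilon$, apart from an inhomogeneous term which tends to zero and has an expansion of order $p$. Then every sequence of solutions as in (H1) has an expansion of order $p$. Its coefficients are obtained recursively as retarded solutions of the linearized system.*

*Proof.* The recursion gives a polynomial that solves the system up to $O(|\epsilon|^{p+1})$. By the mean value formula, its difference from the solution satisfies a linear system with convergent coefficients and right side $O(|\epsilon|^{p+1})$. Apply (H2). ∎

For $\emptyset\ne I\subset\{1,2,3\}$, a subscript $I$ denotes the coefficient of $\epsilon^I=\prod_{j\in I}\epsilon_j$. *Formal* identities are understood modulo $\epsilon_1^2,\epsilon_2^2,\epsilon_3^2$.

## 3. Conserved sources

By (2.1), a source $S=E(\tilde u)$ must satisfy $B_{\tilde u}S=0$. We achieve this by adding $d$ streams of signed density, which move so slowly that they never leave the laboratory.

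Fix a compact set $C\subset\{t>t_0,\ |\mathbf x|<r_0\}$, where $r_0<r_1<1$. Put
$$K=\{t\ge t_0,\ |\mathbf x|\le r_1\}.$$
Choose a smooth function $\delta(t)>0$ so small that $\int\delta<r_1-r_0$ and the frame
$$Y_0=\partial_t,\qquad Y_k=\partial_t+\delta(t)\partial_{\mathbf x^k}\quad(1\le k\le n)$$
is timelike on $\overline U$. Extend each $Y_k$ to a future timelike vector field on $M$. Let $\Theta_k(\tilde g)$ be the tensor whose trace reversal is $Y_k^\flat\otimes Y_k^\flat$, both operations being taken with respect to $\tilde g$.

**Proposition 3.1.** *Let $f_1,f_2,f_3$ be smooth real pairs supported in $C$, and let $f=\sum\epsilon_jf_j$. There are an experiment $\tilde u=u+v$ and functions $\rho_0,\dots,\rho_n$, supported in $K$, such that eventually on $M$*
$$
N(\tilde u)=E(\tilde u)=S:=f+\Big(\sum_k\rho_k\Theta_k(\tilde g),\,0\Big), \tag{3.1}
$$
$$
\sum_k(Y_k\rho_k)Y_k+\sum_k\rho_k\operatorname{div}_{\tilde g}(Y_k\otimes Y_k)=-(B_{\tilde u}f)^\sharp . \tag{3.2}
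$$
*The sequences $v,\rho,S$ have expansions of every order, with zero constant term. The coefficients of $v$ are supported in $J^+(K)$.*

*Proof.* Equation (3.2) says that $B_{\tilde u}S=0$. Since the $Y_k$ form a frame on $U$, it can be written there as
$$Y_k\rho_k=A_k(x,v,\nabla v,\rho;\epsilon).$$
Multiply $A_k$ by a cutoff in $C_c^\infty(\mathbb B)$ equal to one for $|\mathbf x|\le r_1$, and extend by zero to $M$. Together with $N(\tilde u)=S$, this is a system as in §2.2. Choose $\Sigma$ with $K\cap J^-(\Sigma)=\emptyset$. Then (H1) and Lemma 2.1 give a solution and its expansions.

The closed set $\{t\ge t_0,\ |\mathbf x|\le r_0+\int_{t_0}^t\delta\}\subset K$ contains $C$ and is forward invariant under each $Y_k$. Outside it the transport equations are linear and homogeneous in $\rho$. Integration along backward integral curves and Gronwall's inequality give $\rho=0$ there. Thus the cutoff has no effect, and (3.2) holds.

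Apply $B_{\tilde u}$ to $N(\tilde u)=S$. By (2.1) we get $B_{\tilde u}\mathcal L_W\tilde u=0$, a homogeneous linear wave equation for $W$. By (H2), $W=0$ eventually on $M$. This proves (3.1). Since $S$ is supported in $K\subset U$, the sequence $\tilde u$ is an experiment. ∎

## 4. The matching experiment

The set $J^+(K)$ is the future of a compact set, in both spacetimes. So we can choose a half-line $\mu_-=\{(t,0):t<t_*\}$ which misses $J^+(K)$ in both.

We will use the Killing transport identity, which expresses $\nabla^2X$ linearly in $X$ and $\nabla\mathcal L_Xg$. Along any curve it is a linear ODE for $(X,\nabla X)$, with a source determined by $\mathcal L_Xg$.

**Proposition 4.1.** *For the experiment in Proposition 3.1 there are formal series*
$$\tilde u'=u'+\sum\epsilon^Iv_I',\qquad S'=\sum\epsilon^IS'_I\quad\text{on }M',\qquad \chi=\mathrm{id}+\sum\epsilon^IX_I\quad\text{on }U,$$
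*the last written in the coordinates $(t,\mathbf x)$, such that formally*
$$
N'(\tilde u')=E(\tilde u')=S'\ \text{ on }M',\qquad \tilde u'=\chi^*\tilde u,\quad S'=\chi^*S\ \text{ on }U. \tag{4.1}
$$
*The $S'_I$ are supported in $K$, the $v'_I$ are supported in $J^+(K)$, and the $X_I$ vanish near $\mu_-$.*

*Proof.* Write $u_\nu,S_\nu$ for the experiment and its source. Let $u'_\nu$ be a matching experiment, with Cauchy hypersurface $\Sigma'$. Then $E(u'_\nu)=S_\nu$ eventually on $M'$, where $S_\nu$ is extended by zero. No rate of convergence is known for $u'_\nu$, so we first fix its gauge.

The wave map equation for $\exp^{g'}(Z_\nu):(M',g'_\nu)\to(M',g')$ is a semilinear wave system for the vector field $Z_\nu$. By (H1) it has solutions $Z_\nu\to0$ vanishing eventually on $J^-(\Sigma')$. The inverse maps $\chi_\nu\to\mathrm{id}$ are defined on any given compact set for large $\nu$. The fields $\hat u_\nu=\chi_\nu^*u'_\nu$ tend to $u'$ and have vanishing gauge vector. Hence, eventually,
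$$
N'(\hat u_\nu)=E(\hat u_\nu)=\chi_\nu^*S_\nu\ \text{ on }M',\qquad \hat u_\nu=\chi_\nu^*u_\nu\ \text{ on }U. \tag{4.2}
$$

We prove by induction on $p$ that $\chi_\nu^*S_\nu$ has an expansion of order $p$. For $p=0$ this holds because $S_\nu=O(|\epsilon|)$. Assume it for $p$. By Lemma 2.1, $\hat u_\nu$ has an expansion of order $p$. On $U$ the isometry $\chi_\nu$ satisfies
$$
\partial_a\partial_b\chi_\nu^c=\Gamma(\hat g_\nu)^e_{ab}\,\partial_e\chi_\nu^c-\big(\Gamma(g_\nu)^c_{ef}\circ\chi_\nu\big)\,\partial_a\chi_\nu^e\,\partial_b\chi_\nu^f .
$$
Fix $x_*\in\mu_-\cap I^-(\Sigma')$. Near this point $\chi_\nu=\mathrm{id}$ for large $\nu$. Along coordinate segments from $x_*$, the equation above is an ODE for $(\chi_\nu,\partial\chi_\nu)$.

Replace the two metrics in this ODE by their expansions of order $p$. The resulting solution is smooth in $\epsilon$ and in the endpoint of the segment. By Gronwall's inequality it differs from $(\chi_\nu,\partial\chi_\nu)$ by $O(|\epsilon|^{p+1})$, with all derivatives in the endpoint, locally uniformly. So $\chi_\nu|_U$ has an expansion of order $p$. Since $S_\nu$ has expansions of all orders and no constant term, $\chi_\nu^*S_\nu$ has an expansion of order $p+1$. This completes the induction.

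Taking coefficients in (4.2) gives (4.1) and the supports of $S'_I$ and $v'_I$. The $X_I$ vanish near $x_*$. By induction on $|I|$, each is a Killing field near $\mu_-$, and so vanishes there. ∎

Equations (3.1), (3.2) and (4.1), with the stated vanishing conditions, determine all coefficients recursively. Each coefficient with index $I$ is therefore multilinear in $(f_j)_{j\in I}$. We extend these maps complex multilinearly. The formal identities then hold for complex $f_j$ supported in $C$.

## 5. The interaction of three plane waves

In this section we work in Minkowski space $(\mathbb R^d,\eta)$, without scalar fields or potential. Let $\xi_0,\dots,\xi_3$ be real, pairwise non-proportional null covectors with
$$\xi_0+\xi_1+\xi_2+\xi_3=0.$$
Then $s_{ij}:=\eta^{-1}(\xi_i,\xi_j)\neq0$ for $i\ne j$. A *polarization* for $\xi$ is a symmetric tensor $e$ with $\bar e(\xi^\sharp,\cdot)=0$. Let $e_j$ be a polarization for $\xi_j$.

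Put $z_j=\epsilon_j\exp(i\xi_j\cdot x)$ for $j=1,2,3$. A *plane wave solution* is a formal metric $G=\eta+\sum G_Iz^I$, with constant tensors $G_I$ and $G_j=e_j$, such that
$$\operatorname{Ric}(G)=\mathsf R\,z_1z_2z_3$$
for a constant tensor $\mathsf R$. Its *amplitude* is $\mathcal A=-2\,\bar e_0^{\,ab}\mathsf R_{ab}$.

**Lemma 5.1.**

(a) *The equations $N(G)_{ij}=0$ determine the $G_{ij}$ uniquely. With $G_{123}=0$ they give a plane wave solution.*

(b) *The amplitude is the same for all plane wave solutions with the given polarizations. It is unchanged when any $e_j$, $0\le j\le3$, is replaced by $e_j+\xi_j\odot w_j$.*

(c) *There are polarizations for which*
$$
\mathcal A=-32\Big(\frac{s_{13}s_{23}}{s_{12}}+\frac{s_{12}s_{23}}{s_{13}}+\frac{s_{12}s_{13}}{s_{23}}\Big)\ne0 .
$$

*Proof.* (a) The coefficient of $G_{ij}$ in $N(G)_{ij}$ is $-2s_{ij}\ne0$. The polarization condition says that $W_j=0$. The Bianchi identity at order $ij$ then gives $s_{ij}W_{ij}=0$. So $W$, and hence $\operatorname{Ric}(G)$, vanishes through second order.

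(b) Since $\xi_1+\xi_2+\xi_3=-\xi_0$ is null, (2.4) shows that changing $G_{123}$ changes $\mathsf R$ by a tensor of the form $\xi_0\odot w$. This does not affect $\mathcal A$.

Pullback by $x\mapsto x+\sum X_Iz^I$, with constant $X_I$, preserves plane wave solutions and leaves $\mathsf R$ unchanged. With $X_j=0$ we can choose $X_{ij}$ so that $W_{ij}=0$, because $s_{ij}\ne0$. Then the $G_{ij}$ are those of (a), which proves the first assertion. A general $X_j$ changes $e_j$ by $i\xi_j\odot X_j^\flat$, which proves the second for $j=1,2,3$. For $j=0$, use $\bar e_0\cdot\mathsf R=e_0\cdot\bar{\mathsf R}$ and the Bianchi identity $\bar{\mathsf R}(\xi_0^\sharp,\cdot)=0$.

(c) The $\xi_j$ span a three-dimensional Lorentzian subspace. Accordingly write $\eta=\eta_3+ds^2+|dy|^2$, with $y\in\mathbb R^{d-4}$. We use the classical Einstein–Rosen ansatz
$$G=\exp(-2\sigma)\,q+\exp(2\sigma)\,ds^2+|dy|^2,$$
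where the metric $q$ and the function $\sigma$ live on $\mathbb R^{1+2}$. The warped product and conformal change formulas give
$$
\operatorname{Ric}(G)=\operatorname{Ric}(q)-2\,d\sigma\otimes d\sigma+(\Box_q\sigma)\big(q-\exp(4\sigma)\,ds^2\big). \tag{5.1}
$$
Take
$$
\sigma=z_1+z_2+z_3,\qquad q=\eta_3+\sum_{i<j}k_{ij}z_iz_j,\qquad k_{ij}=-\frac2{s_{ij}}\,\xi_i\odot\xi_j .
$$
All three first-order coefficients of $G$ equal $e=2(ds^2-\eta_3)$. Since $\bar e=4ds^2+2|dy|^2$, this is a polarization for every $\xi_j$. Take $e_0=e$ as well.

We have $\operatorname{tr}k_{ij}=-4$ and $k_{ij}\big((\xi_i+\xi_j)^\sharp,\cdot\big)=-2(\xi_i+\xi_j)$. So the coordinates are formally harmonic for $q$. Therefore
$$
\operatorname{Ric}(q)=\sum_{i<j}s_{ij}k_{ij}z_iz_j=2\,d\sigma\otimes d\sigma .
$$
With $l$ denoting the remaining index, we also get
$$
\Box_q\sigma=q^{ab}\partial_a\partial_b\sigma=\sum_{i<j}k_{ij}(\xi_l^\sharp,\xi_l^\sharp)\,z_1z_2z_3=-4\sum_{i<j}\frac{s_{il}s_{jl}}{s_{ij}}\,z_1z_2z_3 .
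$$
By (5.1), $G$ is a plane wave solution, $\mathsf R$ has no $dy$ components, and $\mathsf R_{ss}=4\sum s_{il}s_{jl}/s_{ij}$. Thus $\mathcal A=-8\mathsf R_{ss}$, which is the stated formula. Each of its three fractions has the sign of $s_{12}s_{13}s_{23}$, so their sum is nonzero. ∎

In physical terms, $\mathcal A$ is a component of the well-known tree-level four-graviton amplitude.

## 6. The interaction of three beams

A family of smooth sections depending on $\tau\ge1$ is *tempered* if each $C^\infty$ seminorm grows at most polynomially in $\tau$. It is *negligible* on an open set if each seminorm there is $O(\tau^{-k})$ for all $k$. We write $\equiv$ for equality modulo negligible families. By (H2), retarded solution operators preserve tempered families and globally negligible families supported in a fixed $J^+(\Sigma)$. The time-reversed statement also holds.

A *ray* is an inextendible future or past null geodesic half-line starting at a point of $U$. Rays are closed embedded curves. For a ray $\gamma$ in $M$, let $\gamma'$ be the ray in $M'$ with the same initial vector. Two rays are *independent* if they lie on different maximal geodesics of $M$, and their primed versions lie on different maximal geodesics of $M'$.

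### 6.1 Beams with conserved sources

We recall the Gaussian beam construction [Ra, FO]. Along a null geodesic there is a complex phase $\theta$ with these properties:

* on the geodesic, $\theta=0$ and $\nabla\theta$ is a prescribed real affine tangent field, of either time orientation;
* $g(\nabla\theta,\nabla\theta)$ vanishes to infinite order on the geodesic;
* locally, $\operatorname{Im}\theta\ge c\operatorname{dist}^2$, where $c>0$ and the distance is to the geodesic.

The Taylor coefficients of $\theta$ solve ODEs along the geodesic. They extend uniquely from any subarc, with these properties preserved.

A *beam* is a family $e^{i\tau\theta}a$, where $a\sim\sum_{k\ge0}\tau^{-k}a_k$ is supported in a thin tube around the geodesic. It satisfies $P(e^{i\tau\theta}a)\equiv0$ if, to infinite order on the geodesic,
$$
i\big(2\nabla_{\nabla\theta}+\Box\theta+\mathsf C\big)a_k+Pa_{k-1}=0,\qquad \mathsf C(h,\psi)=\Big(2\sum_l\psi_l\,d\phi_l\odot d\theta,\,0\Big), \tag{6.1}
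$$
where $a_{-1}=0$. These are linear ODEs for the Taylor coefficients. They are uniquely solvable with arbitrary data on a transversal hypersurface.

**Lemma 6.1.** *Let $\gamma$ be a future (past) ray from $x$, and let $y\in\gamma\setminus\{x\}$. Let $\xi^\sharp\neq0$ be tangent to $\gamma$ at $y$, and let $e$ be a polarization for $\xi$. There is a tempered family $f$, supported in an arbitrarily small fixed neighbourhood of $x$, with the following properties.*

(a) *$B_uf\equiv0$.*

(b) *The retarded (advanced) solutions of $Pv=f$ and $P'v'=f$ are beams modulo negligible families. They are negligible off $\gamma$ and $\gamma'$ respectively, and $w(v)\equiv0$, $w'(v')\equiv0$.*

(c) *The beam in $M$ has $d\theta(y)=\xi$ and $a_0(y)=(e,0)$.*

(d) *The two beams agree near a short initial arc. From the last part of this arc onward, each leading amplitude has the form $(\alpha,0)$ along its ray, where $\alpha$ is a polarization for $d\theta$ and $(2\nabla_{\nabla\theta}+\Box\theta)\alpha=0$.*

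*Proof.* We treat a future ray. Choose $\theta$ with $d\theta(y)=\xi$. A bar on a pair will mean the trace reversal of its tensor part. We have
$$
w(e^{i\tau\theta}a)\sim\tau e^{i\tau\theta}\sum\tau^{-k}w_k,\qquad w_k=i\,\bar a_k(\nabla\theta,\cdot)+\operatorname{div}\bar a_{k-1}.
$$
The map $b\mapsto b(\nabla\theta,\cdot)$ on symmetric tensors has a smooth right inverse: if $\omega(\nabla\theta)=1$, take $w\mapsto\omega\odot w-w(\nabla\theta)\,\omega\otimes\omega$. So we can choose the data for (6.1) successively, on a transversal hypersurface through $y$, so that $a_0(y)=(e,0)$ and every $w_k$ vanishes on that hypersurface.

By (2.4), the $w_k$ satisfy the transport equations of $P_1$. They therefore vanish to infinite order on the whole geodesic. The scalar part of $a_0$ solves a homogeneous ODE along the geodesic, so it vanishes there.

Let $\kappa$ be a function on the tube which rises from $0$ to $1$ on a short arc just after $x$. Put
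$$v^\circ=e^{i\tau\theta}(\kappa a+b),\qquad b\sim\sum\tau^{-k}b_k,\qquad b_0=0.$$
Here the $b_k$ have zero scalar part and are defined, using the right inverse, by
$$i\,\bar b_{k+1}(\nabla\theta,\cdot)=-\operatorname{div}\bar b_k-\bar a_k(\nabla\kappa,\cdot).$$
They are supported in the small compact set $\operatorname{supp}d\kappa\cap\operatorname{supp}a$. Then $w(v^\circ)\equiv0$, and $Pv^\circ$ is negligible off that set.

Let $f$ be $Pv^\circ$ multiplied by a cutoff equal to one near that set. Then $f\equiv Pv^\circ$, so $v\equiv v^\circ$. Also $B_uf\equiv P_1w(v^\circ)\equiv0$.

In $M'$, use the same $\theta,a,\kappa,b$ near the initial arc, and continue the Taylor series of $\theta$ and $a_k$ along $\gamma'$. The $w_k$ again vanish to infinite order, and the same argument applies. ∎

### 6.2 What the data see

A *vertex at $y$* consists of a past ray $\gamma_0$ and future rays $\gamma_1,\gamma_2,\gamma_3$ such that

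* the rays are pairwise independent;
* $y$ is the only point common to all four, and is not an initial point;
* their tangent lines at $y$ span a three-dimensional space.

**Proposition 6.2.** *Let $\gamma_0,\dots,\gamma_3$ be a vertex at $y\in M$.*

(i) *The rays $\gamma_0',\dots,\gamma_3'$ have a common point.*

(ii) *If $M'=M$ with the same laboratory, and $g'=\Omega^2g$ with $\Omega>0$, then $\Omega(y)=1$.*

*Proof.* Distinct null geodesics meet in a discrete set. Moving the initial points $x_j$ slightly along the rays, we may assume that $x_i\notin\gamma_j\cup\gamma_j'$ for $i\ne j$.

A plane contains at most two null lines, so any three of the tangent lines are linearly independent. Hence there are nonzero covectors $\xi_j$, with $\xi_j^\sharp$ tangent to $\gamma_j$ at $y$, such that $\sum\xi_j=0$. Choose the $e_j$ as in Lemma 5.1(c). Take $f_0,\dots,f_3$ from Lemma 6.1, with $\operatorname{supp}f_i$ disjoint from $\gamma_j\cup\gamma'_j$ for $i\neq j$.

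Apply §§3–4 to $f_1,f_2,f_3$, with a fixed compact set $C$ containing their supports and $x_1,x_2,x_3$. The expansion in $\epsilon$ is taken for each fixed $\tau$. From now on we use only the recursion for its coefficients. By (H2) and Killing transport, all these coefficients are tempered. Define
$$
\mathcal I=\int_U\langle v_{123},f_0\rangle,\qquad \mathcal I'=\int_U\langle v'_{123},f_0\rangle .
$$

**Step 1: the waves in $M$.** By (3.2), the $\epsilon_j$ coefficient of $\rho$ solves a linear transport system with source $-(B_uf_j)^\sharp\equiv0$. So it is negligible, $S_j\equiv f_j$, and $v_j$ is the beam of Lemma 6.1 modulo a negligible family. Denote its phase by $\theta_j$.

For $|I|\ge2$, each source term in the equation for the $\epsilon^I$ coefficient of $\rho$ contains one of the following, possibly differentiated:

* a lower coefficient of $\rho$;
* a product of some $f_j$ and some $v_J$ with $j\notin J$.

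For $|I|=2$ all these terms are negligible, by the choice of supports. Thus $S_{ij}\equiv0$ and
$$Pv_{ij}\equiv-D^2N(v_i,v_j).$$

Modulo a negligible family, the right side is a locally finite sum of terms $\tau^2e^{i\tau(\theta_i+\theta_j)}c$. Each $c\sim\sum\tau^{-k}c_k$ is supported near a point of $\gamma_i\cap\gamma_j$. At such a point $d\theta_i+d\theta_j$ is not null, since it is a sum of two non-proportional null covectors. Dividing successively by the principal symbol of $P$, we obtain
$$
v_{ij}\equiv\sum_{\gamma_i\cap\gamma_j}e^{i\tau(\theta_i+\theta_j)}b,\qquad b\sim\sum_{k\ge0}\tau^{-k}b_k, \tag{6.2}
$$
with the same supports. In particular $v_{ij}$ is negligible off $\gamma_i\cap\gamma_j$. The description of the source terms now gives $S_{123}\equiv0$ as well.

**Step 2: the waves in $M'$.** Put $O_I=U\setminus\bigcup_{j\in I}(\gamma_j\cup\gamma_j')$. This open set is connected, because the curves have codimension at least three. It contains $\mu_-$, and it contains $\operatorname{supp}f_k$ for every $k\in\{0,1,2,3\}\setminus I$. We claim that
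$$
S_I'\equiv S_I\ \text{ for all }I,\qquad X_I\text{ is negligible on }O_I\ \text{ for }|I|\le2 .
$$

We use induction on $|I|$. By (4.1), each term of $S_I'-S_I$ contains factors $S_J$ and $X_{J'}$, possibly differentiated, where $J,J'\subset I$ are disjoint and nonempty. If $|J|\ge2$, then $S_J\equiv0$. If $J=\{j\}$, then $S_j\equiv f_j$, and $X_{J'}$ is negligible near $\operatorname{supp}f_j$. Thus $S'_I\equiv S_I$.

As in Step 1, it follows that $v_j'$ is the beam along $\gamma_j'$, and that $v'_{ij}$ has the form (6.2). By (4.1),
$$
v'_I-v_I=\mathcal L_{X_I}u+\big(\text{terms containing some }X_J,\ J\subsetneq I\big). \tag{6.3}
$$
For $|I|\le2$ this shows that $\mathcal L_{X_I}g$ is negligible on $O_I$. Killing transport along paths in $O_I$ starting on $\mu_-$ shows that $X_I$ is negligible there. This proves the claim.

Now take $I=\{1,2,3\}$ in (6.3). The terms in parentheses are negligible near $\operatorname{supp}f_0$. By (2.2),
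$$
\mathcal I'-\mathcal I\equiv-2\int(B_uf_0)(X_{123})\equiv0. \tag{6.4}
$$

**Step 3: asymptotics.** Let $v_0$ be the advanced solution of $Pv_0=f_0$. Since $w(v_0)\equiv0$, (2.4) gives $Lv_0\equiv f_0$. The equation $E(\tilde u)=S$ gives $Lv_{123}\equiv-H$, where
$$H=\sum_{i<j}D^2E(v_{ij},v_l)+D^3E(v_1,v_2,v_3)$$
and $l$ is the remaining index. The supports of $v_{123}$ and $v_0$ meet inside the fixed compact set $J^+(K)\cap J^-(\operatorname{supp}f_0)$. By self-adjointness of $L$,
$$\mathcal I\equiv-\int_M\langle H,v_0\rangle .$$
The integrand is negligible off $\gamma_0\cap\gamma_1\cap\gamma_2\cap\gamma_3$. The same statements hold in $M'$. In particular, $\mathcal I'\equiv0$ if the primed rays have no common point.

Put $\Phi=\theta_0+\theta_1+\theta_2+\theta_3$. Each term of $E$ contains at most two derivatives in total. So near $y$,
$$\langle H,v_0\rangle\equiv\tau^2e^{i\tau\Phi}\big(c_0+O(\tau^{-1})\big).$$
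Only terms in which two derivatives fall on the exponentials contribute to $c_0(y)$, or to $b_0(y)$ in (6.2). These terms are computed by freezing $g$, the $d\theta_j$ and the leading amplitudes at $y$.

The scalar parts of the leading amplitudes of the four beams vanish at $y$. By (2.3), it follows that $b_0(y)=(G_{ij},0)$, with $G_{ij}$ as in Lemma 5.1(a). Consequently $c_0(y)=\mathcal A$.

We have $\Phi(y)=0$, $d\Phi(y)=0$, and $\operatorname{Im}\Phi\ge c|x-y|^2$ near $y$. Substitute $x-y=\tau^{-1/2}z$. Dominated convergence gives
$$
\lim_{\tau\to\infty}\tau^{d/2-2}\,\mathcal I=-\mathcal A\int_{T_yM}e^{i\Phi''(y)(z,z)/2}\,dV_{g(y)}(z)\ne0. \tag{6.5}
$$
Together with (6.4), this proves (i).

**Step 4: the conformal factor.** In case (ii), $\Omega=1$ on $U$, and $\gamma'_j=\gamma_j$ as sets. The eikonal equation is conformally invariant, so the phases for $g$ and $g'$ have the same Taylor series along the rays.

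Consider one ray, with leading amplitudes $\alpha,\alpha'$ as in Lemma 6.1(d). Let $Z_1,Z_2$ be $g$-parallel along it and orthogonal to it. Then $\alpha(Z_1,Z_2)$ is annihilated by the scalar transport operator $2\nabla\theta+\Box_g\theta$.

The fields $\Omega^{-1}Z_i$ are $g'$-parallel modulo $\dot\gamma$. Moreover $\alpha'(\dot\gamma,Z_i)=0$, because $\alpha'$ is a polarization. Hence $\Omega^{-2}\alpha'(Z_1,Z_2)$ is annihilated by the scalar transport operator of $g'$, which is
$$
\Omega^{-2}\big(2\nabla\theta+\Box_g\theta+(d-2)\,g(\nabla\theta,\nabla\log\Omega)\big).
$$
The amplitudes agree initially, so $\Omega^{-2}\alpha'(Z_1,Z_2)=\Omega^{1-d/2}\alpha(Z_1,Z_2)$.

A symmetric form that vanishes on $\ker\xi\times\ker\xi$ has the form $\xi\odot w$. Put $\Omega_0=\Omega(y)$ and $\beta=\Omega_0^{1-d/2}$. The primed polarizations at $y$ are therefore
$$e_j'=\Omega_0^2\,\beta\,e_j+\xi_j\odot w_j .$$
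By Lemma 5.1(b) we may drop the $w_j$. The Ricci tensor is invariant under constant rescaling of the metric, so $\mathsf R'=\beta^3\mathsf R$ and $\mathcal A'=\Omega_0^{-2}\beta^4\mathcal A$. The volume form in (6.5) gains a factor $\Omega_0^d$. Thus
$$\mathcal I'/\mathcal I\to\Omega_0^{d-2}\beta^4=\Omega_0^{2-d}.$$
By (6.4) and (6.5) this limit equals $1$. Hence $\Omega_0=1$. ∎

## 7. Reconstruction of the spacetime

### 7.1 Causal preliminaries

We use the following standard facts about globally hyperbolic spacetimes [BEE, Chs. 9–10; O, Chs. 10, 14].

**(G1)** The relation $\le$ is closed, $J^+(y)=\overline{I^+(y)}$, and $I^+(y)=\operatorname{int}J^+(y)$. The endpoints of a causal curve are chronologically related unless the curve is an unbroken null pregeodesic.

Let $\mathcal C$ be the set of null vectors $\zeta$ for which $\exp(s\zeta)$ is defined, and is not chronologically related to the base point, for some $s>1$. These are the vectors whose geodesic segments end strictly before the cut point. By (G1), such a segment, and each of its subsegments, is the only causal curve between its endpoints.

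**(G2)** The set $\mathcal C$ is open in the bundle of null vectors, by lower semicontinuity of the null cut function. It contains all sufficiently short null vectors at each point. At each $\zeta\in\mathcal C\cap T_yM$, the map $\exp_y$ is nonsingular.

Let $\mathcal C^+_y$ and $\mathcal C^-_y$ be the sets of future and past vectors $\zeta\in\mathcal C\cap T_yM$ with $\exp\zeta\in U$. Put
$$F(y)=J^+(y)\cap U,\qquad T_{\mathbf x}(y)=\inf\{t:(t,\mathbf x)\in F(y)\},$$
and let $\partial F(y)$ be the boundary of $F(y)$ in $U$.

The lines $\mathbb R\times\{\mathbf x\}$ are inextendible timelike curves, so $T_{\mathbf x}(y)>-\infty$. Hence $F(y)$, which is nonempty, is the union of the upward vertical half-lines starting on $\partial F(y)$.

Each point of $\partial F(y)\setminus\{y\}$ is the endpoint of a null geodesic from $y$, and shortening this geodesic slightly gives an element of $\mathcal C_y^+$. If $y\in U$, short future null vectors also belong to $\mathcal C_y^+$. Reversing time where necessary, we obtain, as in [OZ]:
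$$
\mathcal C_y^\pm\text{ are nonempty and open in the null cone, and }\exp\mathcal C^+_y\text{ is dense in }\partial F(y). \tag{7.1}
$$

**Lemma 7.1.** *Let $y\in M$, and let $\tilde y$ be a point of $M$ or $M'$ with $F(\tilde y)=F(y)$.*

(a) *If $\zeta\in\mathcal C_y^+$ and $x=\exp\zeta\ne\tilde y$, then $x=\exp\tilde\zeta$ for some $\tilde\zeta\in\mathcal C^+_{\tilde y}$, and the two geodesics coincide near $x$.*

(b) *If $\tilde y\in M$, or if $y\in U$, then $\tilde y=y$.*

*Proof.* (a) For $s$ slightly larger than $1$, the point $\exp(s\zeta)$ lies in $\partial F(y)=\partial F(\tilde y)$. Follow a causal curve from $\tilde y$ to $x$, and then the geodesic to $\exp(s\zeta)$. By (G1) the result is an unbroken null geodesic.

(b) Suppose that $\tilde y\in M\setminus\{y\}$. By (a), the two points lie on one null geodesic, and by symmetry we may assume $y<\tilde y$. Apply (a) to two non-proportional vectors in $\mathcal C_y^+$. Both segments pass through $\tilde y$, which contradicts their uniqueness as causal curves.

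Suppose that $y\in U$ and $\tilde y\ne y$. Then $\tilde y<y$. Continue a causal curve from $\tilde y$ to $y$ by a short null geodesic in a different direction. Its endpoint lies in both $I^+(\tilde y)$ and $\partial F(y)$, which is impossible. ∎

**Lemma 7.2.** *Fix $y\in M$ and a ray $\gamma$. For all but countably many null lines in $T_yM$, every ray passing through $y$ tangent to that line is independent of $\gamma$.*

*Proof.* Consider the maximal geodesics containing $\gamma$ and $\gamma'$. Their intersections with $U$ have countably many components. A ray that is not independent of $\gamma$ begins along one of these components. Each component lies on a single maximal geodesic of $M$, which passes through $y$ at most once. ∎

### 7.2 First intersections

A *probe* is a pair of independent future rays $\gamma_1,\gamma_2$ such that neither initial point lies on the other ray, in $M$ or in $M'$. This notion is symmetric in the two spacetimes.

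Every $y\in M$ is the first intersection point of a probe. To see this, use (7.1) and Lemma 7.2 to choose two vectors in $\mathcal C^-_y$ whose reversed geodesics give independent rays. Then move the initial points slightly along the rays. By the uniqueness property of $\mathcal C$, the rays do not meet before $y$. By (G2), for all $y$ near a given point, the initial points can be kept in one compact subset of $U$.

**Proposition 7.3.** *Suppose that the rays of a probe first meet at $y\in M$. Then they belong to a vertex at $y$. Moreover, $\gamma_1'$ and $\gamma_2'$ meet, and their first intersection point $y'$ satisfies $F(y')=F(y)$.*

*Proof.* Take $\zeta\in\mathcal C_y^+$, and let $\gamma_0$ be the past ray from $x_0=\exp\zeta$ through $y$. By Lemma 7.2, $\gamma_0$ is independent of $\gamma_1$ and $\gamma_2$ for a dense set of $\zeta$. Fix such a $\zeta$.

The three tangent lines at $y$ span a three-dimensional Lorentzian space, whose null lines form a circle. The geodesics tangent to those lines on the circle that are close to the tangent of $\gamma_1$ reach $U$ in the past of $y$. By Lemma 7.2, one of them gives a future ray $\gamma_3$ through $y$ which is independent of the other three rays.

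Any other common point of the four rays would come after $y$ on $\gamma_1$. It would therefore lie on $\gamma_0$ between $y$ and $x_0$. This contradicts the uniqueness property of $\zeta\in\mathcal C$. So the four rays form a vertex at $y$.

By Proposition 6.2(i), the primed rays have a common point $z'$. Hence $y'$ exists, and
$$y'\le z'\le x_0.$$
The point $y'$ does not depend on $\zeta$, and the points $x_0$ are dense in $\partial F(y)$. Since $F(y')$ is closed in $U$ and invariant under increasing $t$, we get $F(y)\subset F(y')$.

Exchanging the two spacetimes and using the same probe gives the reverse inclusion. ∎

### 7.3 Proof of the theorem

By Proposition 7.3 and Lemma 7.1(b), there is a unique bijection $\Psi:M\to M'$ such that
$$F(\Psi(y))=F(y),$$
and $\Psi$ is the identity on $U$. In particular $T_{\mathbf x}=T'_{\mathbf x}\circ\Psi$.

**$\Psi$ is a homeomorphism.** Let $y_k\to y$. For large $k$, choose probes for $y_k$ with initial points in a fixed compact set $C\subset U$. Fix $x\in I^+(y)\cap U$. Then, for large $k$, the points $\Psi(y_k)$ lie in the compact set $J^+(C)\cap J^-(x)\subset M'$.

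Let $z'$ be a limit point. Every point of $I^+(y)\cap U$ lies in $F(y_k)=F(\Psi(y_k))$ for large $k$, and hence in $F(z')$. Taking closures gives $F(y)\subset F(z')$. The reverse inclusion follows in the same way. Thus $z'=\Psi(y)$, and $\Psi$ is continuous. By symmetry, so is $\Psi^{-1}$.

**$\Psi$ is a conformal diffeomorphism.** Let $\zeta\in\mathcal C^+_y$ and $\exp\zeta=(t,\mathbf x)$. We claim that $T_{\mathbf x}$ is smooth near $y$, and that $dT_{\mathbf x}(y)$ is a nonzero multiple of $\zeta^\flat$.

By (G2), there is a smooth local solution $\zeta(z,x)\in T_zM$ of $\exp_z\zeta(z,x)=x$ extending the given vector. Put $\varsigma(z,x)=\frac12g(\zeta(z,x),\zeta(z,x))$. By the first variation formula, $d_z\varsigma=-\zeta^\flat$, and $d_x\varsigma$ is dual to the final tangent of the geodesic. Hence $\partial_t\varsigma\ne0$. The implicit function theorem gives a smooth solution $t(z)$ of $\varsigma\big(z,(t(z),\mathbf x)\big)=0$. The corresponding null vectors lie in $\mathcal C$, by (G2), so $t(z)=T_{\mathbf x}(z)$. This proves the claim.

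Since $\Psi$ is injective and fixes $U$, we have $\exp\zeta\ne\Psi(y)$. By Lemma 7.1(a), the claim also applies in $M'$. So $T'_{\mathbf x}$ is smooth near $\Psi(y)$, with null differential at that point.

Choose a basis $\zeta_1,\dots,\zeta_d$ of $T_yM$ from $\mathcal C_y^+$. The corresponding functions $\mathbf T=(T_{\mathbf x_1},\dots,T_{\mathbf x_d})$ form a chart near $y$. By continuity, $\Psi^{-1}=\mathbf T^{-1}\circ\mathbf T'$ near $\Psi(y)$. Thus $\Psi^{-1}$ is smooth, and by symmetry so is $\Psi$.

For every $\zeta\in\mathcal C_y^+$, the covector $\zeta^\flat$ is null for both $g$ and $\Psi^*g'$. Two Lorentzian forms in dimension at least three whose null cones share a nonempty open subset are positive multiples of each other. Hence $\Psi^*g'=\Omega^2g$ with $\Omega>0$.

**$\Psi$ is an isometry.** Identify $M'$ with $M$ by $\Psi$. By Proposition 7.3 there is a vertex at every point. Proposition 6.2(ii) then gives $\Omega=1$ everywhere. ∎
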